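# FOURIER'S LAW AT FIXED COUPLING FOR A THERMOSTATTED CHAIN OF GEODESIC FLOWS.

Claude

*Autonomous unpublished manuscript*

*Abstract. Ruelle obtained Fourier's law for a deterministic chain of geodesic flows with isokinetic thermostats. His result holds to leading order in the coupling $\lambda$ at fixed length $N$, and for approximately self-consistent temperatures. We study the same chain, with nodes moving on a hyperbolic surface, when $\lambda$ is small but fixed and $N\to\infty$. We prove that exactly self-consistent temperature profiles exist and that the heat current is of order $1/N$. The conductivity and the profile are those of weak-coupling theory, up to an error which is small in $\lambda$ uniformly in large $N$. In place of linear response we use an inequality that bounds the distance to local equilibrium by the entropy production.*

## 0. Introduction.

Fourier's law describes long systems with given forces, so a derivation from mechanics has to control the limit $N\to\infty$ at fixed coupling (see [6]). Ruelle [17] considered a chain of geodesic flows in which a Gaussian thermostat freezes the kinetic energy of each node. He called a temperature profile *stable* if no interior thermostat supplies energy on average. Using Dolgopyat's linear response theorem [11], he found a current $\sim\lambda^2/N$, up to a remainder $o(\lambda^2)$.

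Two questions remained. The remainder is not controlled in $N$, so that for a given $\lambda$ the result says nothing about long chains. Also, only approximately stable profiles were constructed.

We settle both questions when the nodes move on a closed surface of curvature $-1$. There is a threshold $\lambda_0$, independent of $N$, below which long chains have exactly stable profiles and carry a current of order $1/N$. The end temperatures are arbitrary.

The dynamics is partially hyperbolic with $N+1$ central directions, and we do not prove that it mixes. Instead we show that a steady state is almost invariant under motions along stable and unstable leaves, with a defect bounded by the entropy production (Section 4). We then show that these motions control all Hölder observables, with constants independent of $N$ (Section 5). The second step is the delicate one, because the foliations are only Hölder and their commutator need not stay away from zero at small scales.

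Self-consistent reservoirs were introduced in [2]. With stochastic reservoirs, Fourier's law is known for harmonic crystals [4], and there are bounds for anharmonic ones [5]. We borrow from [1] and [5] the idea of bounding currents by entropy production. For deterministic dynamics, Dolgopyat and Liverani [12] take a weak-coupling limit at fixed size. Canestrari, Liverani and Olla [9] derive the heat equation for a chaotically forced harmonic chain, with a small parameter that vanishes faster than $N^{-6}$. Tsujii and Zhang [18] prove exponential mixing near time-one maps of generic volume-preserving three-dimensional Anosov flows, where there is one central direction. Our use of stable and unstable paths descends from the theory of accessibility [8], and Appendix A adapts to long chains estimates of the kind found in [10] and [15].

Some things are not proved here. The thermostats are not removed, and variable curvature and higher dimension are not treated. We also do not show that the stable profile is unique, or that $N$ times the current converges: we confine its limit points to an interval of relative width $O(\lambda^\alpha)$.

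## 1. The chain and its steady states.

Let $M$ be a closed oriented surface of curvature $-1$, and $\Sigma=\Gamma\backslash{\rm PSL}_2({\bf R})$ its unit tangent bundle. The geodesic field $Z$ and the horocycle fields $U,S$ satisfy
$$[Z,U]=-U,\qquad [Z,S]=S,\qquad [S,U]=2Z .$$
We declare them orthonormal and call $d$ the resulting distance. The letter $Y$ stands for any of the three, and $Y_j$ acts on the $j$-th factor of $\Sigma^{N+1}$.

Node $j\in\{0,\dots,N\}$ has unit mass, state $x_j\in\Sigma$, position $q_j\in M$, inverse temperature $\beta_j$ and speed $v_j=\beta_j^{-1/2}$. Bond $i\in\{1,\dots,N\}$ has energy $\lambda W_i=\lambda W(q_{i-1},q_i)$, with $\lambda>0$. We assume that $W$ is smooth and is not the sum of a function of its first argument and a function of its second. The thermostats cancel the tangential forces, so the time evolution $(f^t)$ is generated by
$$F=\sum_jv_jZ_j-\lambda\sum_jv_j^{-1}\Big(Z_j^\perp\sum_iW_i\Big)\Theta_j .$$
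Here $\Theta$ rotates the velocity and $Z^\perp$ differentiates in the direction normal to it. This is the flow (1.2) of [17]. For $\lambda=0$ we write $f_\times^t$, and $\rho_\times$ is the normalized volume.

The power delivered to node $i$ through bond $i$ is $\lambda I_i$, where $I_i=-v_iZ_iW_i$. An invariant measure $\rho$ thus carries the currents $J_i=\lambda\rho(I_i)$. Define the *local equilibrium* probability measure
$$\mu={\rm const}\cdot\exp\Big(-\lambda\sum_i\beta_{i-1}W_i\Big)\rho_\times .$$
Since $\Theta Z^\perp W=-ZW$, the divergence of $F$ with respect to $\rho_\times$ is $\lambda\sum_{i,j}\beta_jv_jZ_jW_i$. Writing $\nabla\beta_i=\beta_i-\beta_{i-1}$, we obtain
$$\sigma:=-{\rm div}_\mu F=\lambda\sum_i\nabla\beta_i\,I_i . \tag{1.1}$$

Let ${\cal S}_0(\beta)$ be the set of weak limit points of $\ell_T=T^{-1}\int_0^Tf^t_*\ell\,dt$, where $\ell$ is a probability measure with smooth positive density. The set ${\cal S}(\beta)$ of *steady states* is the closed convex hull of all limits of measures $\rho_n\in{\cal S}_0(\beta^n)$ with $\beta^n\to\beta$. By approximation in $L^1$, it contains the limit points of $\ell_T$ for every absolutely continuous $\ell$.

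Steady states are invariant. They are also $u$-Gibbs states, as in [17], because $u$-Gibbs states form a convex set that depends upper semicontinuously on the dynamics ([3], Section 11.2). We shall not need this last fact.

A *stable temperature profile* (STP) is a pair $(\beta,\rho)$ with $\rho\in{\cal S}(\beta)$ and $J_1=\dots=J_N=:J$. Since $\rho(FW_i)=0$, this says exactly that the interior thermostats do no work on average.

As in [17], let
$$\Phi(v_{i-1},v_i)=\int_{-\infty}^\infty\rho_\times\big(I_i\cdot I_i\circ f_\times^t\big)\,dt .$$
Correlations of smooth functions under the geodesic flow decay exponentially [16]. Hence the integral converges and $\Phi$ is smooth. By scaling, $\Phi(v,v)=v\Phi(1,1)$.

The positivity of $\Phi$, assumed in [17], holds automatically here. Let $W_{pp'}$ be the coefficients of $W$ in a real orthonormal eigenbasis of the Laplacian, with $p=0$ for the constants. Spherical averaging acts on the $p$-th eigenfunction by a scalar $\varphi_p(t)$. For $p\ne0$ this function is positive definite and decays exponentially, so $\hat\varphi_p$ is nonnegative, analytic and not identically zero. Plancherel's formula gives
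$$\Phi(v,v')=\sum_{p,p'\ne0}\frac{W_{pp'}^2}{2\pi vv'}\int\omega^2\,\hat\varphi_p(\omega/v)\,\hat\varphi_{p'}(\omega/v')\,d\omega>0 .$$

Finally, put $d_j(x,y)=\sum_me^{-|m-j|}d(x_m,y_m)$ and $\nu=\rho-\mu$. The distance to local equilibrium near node $j$ is
$${\cal N}_j=\sup\big\{|\nu(g)|:\ |g(x)-g(y)|\le d_j(x,y)^\theta\ \text{for all }x,y\big\}.$$

## 2. Theorem.

*Let $K\subset(0,\infty)$ be a compact interval. There are positive constants $\lambda_0,\varepsilon_0,\alpha,\theta,C_0$, depending only on $M,W,K$, with the following property. Let $0<\lambda\le\lambda_0$ and $\beta_0,\beta_N\in K$, and put $\Delta=\beta_N^{1/2}-\beta_0^{1/2}$. Assume either*

*(i) $|\beta_N-\beta_0|\le\varepsilon_0$, with $N\ge1$ arbitrary, or*

*(ii) $N\ge\lambda^{-2}$.*

*Then there is an STP with these end values such that*
$$\big|NJ-\lambda^2\Phi(1,1)\Delta\big|\le C_0\lambda^2|\Delta|\big(\lambda^\alpha+|\Delta|N^{-1/2}\big), \tag{2.1}$$
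$$\max_j\big|\beta_j^{1/2}-\beta_0^{1/2}-j\Delta/N\big|\le C_0|\Delta|\big(\lambda^\alpha+|\Delta|N^{-1/2}\big), \tag{2.2}$$
$$\sum_j{\cal N}_j^2\le C_0\lambda^2\Delta^2/N . \tag{2.3}$$
*In case (i), these bounds hold for every STP with $\max_j|\beta_j-\beta_0|\le2\varepsilon_0$.*

In particular, for fixed $\lambda$ and $\Delta\neq0$, all limit points of $NJ$ as $N\to\infty$ equal $\lambda^2\Phi(1,1)\Delta\,(1+O(\lambda^\alpha))$. The quantity called $\kappa(N)$ in [17] counts the power at both ends of a bond and corresponds to $2J$. The constants therefore agree.

**Conventions.** The letters $c$ and $C$ denote small and large absolute constants occurring in exponents, and may change from line to line. We choose parameters $\delta\gg\theta\gg\varepsilon$ in this order, each small compared with the absolute constants and with the preceding ones. The choice of $\theta$ also depends on $M$ and $K$. We put $a=\varepsilon^{-2}$ and take $\lambda_0$ last. The symbols $\lesssim$ and $O(\cdot)$ hide factors depending on $M,W,K,\delta,\theta,\varepsilon$, but never on $N$, $\lambda$ or the profile. For sequences indexed by nodes or bonds, $\|\cdot\|$ is the $\ell^2$ norm.

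In Sections 3–6 the profile is *narrow*, meaning that $|v_j/v_0-1|\le\varepsilon$ for all $j$. We change the unit of time so that $v_0=1$. Appendix C removes narrowness for long chains.

## 3. Stable and unstable moves.

A *weight* is a positive sequence $w$ with $e^{-1}\le w_{m+1}/w_m\le e$. It defines the distance $d_w(x,y)=\sum w_md(x_m,y_m)$. By Gronwall's inequality, $f^t$ has Lipschitz constant at most $e^{2|t|}$ for every $d_w$.

**Lemma 3.1.** *There are continuous vector fields $V_j^u,V_j^s$ that generate flows $\psi^u_{j,t},\psi^s_{j,t}$. Call one of these maps, with $|t|\le1$, a move at $j$. Every move $\psi$ at $j$ has the following properties.*

*(a) The $m$-th components of $V_j^u-U_j$ and $V_j^s-S_j$ are $O(\lambda e^{-a|m-j|})$. If $\psi$ is unstable and $s\ge0$, then*
$$d\big((f^{-s}\psi x)_m,(f^{-s}x)_m\big)\lesssim|t|\,e^{-s/2}e^{-a|m-j|}.$$
*If $\psi$ is stable, the same holds with $f^s$.*

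*(b) For every weight, $d_w(\psi x,\psi y)\lesssim d_w(x,y)+w_j^{C\varepsilon}d_w(x,y)^{1-C\varepsilon}$.*

*(c) There is a function $R_\psi>0$ with $|\log R_\psi|\lesssim\lambda|t|$ and $|R_\psi(x)-R_\psi(y)|\lesssim d_j(x,y)^c$, such that the operator ${\cal T}_\psi G=R_\psi\cdot G\circ\psi$ preserves $\mu$-integrals.*

The proof is in Appendix A. We call ${\cal T}_\psi G-G$ a *coboundary*. If $\psi$ is a product of moves, ${\cal T}_\psi$ is the corresponding product of operators, and ${\cal T}_\psi G-G$ is a sum of coboundaries, one for each factor. We shall use the identity
$$\int H\,({\cal T}_\psi G-G)\,d\mu=\int(H\circ\psi^{-1}-H)\,G\,d\mu . \tag{3.1}$$

## 4. Coboundaries and entropy production.

Fix an absolute constant $c_0>0$, smaller than the absolute Hölder exponents met in Sections 5, 6 and Appendix B. For an integer $l\ge1$, say that $G$ is *of class $(k,l)$* if $|G|\le1$ and $|G(x)-G(y)|\le e^ld_k(x,y)^{c_0}$. Put
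$$\gamma_k=\lambda\sum_me^{-|m-k|}|\nabla\beta_m| .$$

**Lemma 4.1.** *Let $\rho\in{\cal S}_0(\beta)$.*

*(a) For an unstable move at $k$ of duration $t$ and continuous $G$, we have $|\rho({\cal T}_\psi G-G)|\lesssim|t|\gamma_k\sup|G|$.*

*(b) There are numbers $\eta_k\ge0$ with $\|\eta\|^2\lesssim\rho(\sigma)+\|\gamma\|^2$ such that $|\rho({\cal T}_\psi G-G)|\le l^3\eta_k$ for every move at $k$ and every $G$ of class $(k,l)$.*

*Proof.* Let $\rho$ be a limit point of $\ell_T$. By (1.1), $f^T_*\ell=h_T\mu$ with
$$\log h_T=\log h_0\circ f^{-T}+\int_0^T\sigma\circ f^{-s}ds .$$
(This is the Kawasaki representation, see [13].) By Lemma 3.1(a), an unstable move at $k$ changes $\log h_T$ by $O(|t|\gamma_k)$, plus a term that tends to zero as $T\to\infty$. Part (a) follows from (3.1) with $H=h_T$. The same formula shows that the relative entropy of $f_*^T\ell$ with respect to $\mu$ is $T\ell_T(\sigma)$ plus a term bounded in $T$. In particular $\rho(\sigma)\ge0$.

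For (b), it remains to treat stable moves. For each $k$, choose a stable coboundary $g_k$ at $k$ built from a function of class $(k,l)$. Let $L$ be a large constant multiple of $l$, and $\cal K$ a residue class of nodes modulo $L$. For $|a_k|\le1$ and $0\le s<L$, set
$$\Psi_s=\sum_{k\in\cal K}\ \sum_{p\ge0,\ s+pL\le T}a_k\,g_k\circ f^{-s-pL}.$$
We claim that
$$\log\mu(e^{\Psi_s})\lesssim(1+T/L)\sum_{k\in\cal K}(a_k^2+\gamma_k^2). \tag{4.1}$$

We remove the terms of $\Psi_s$ one by one, always taking a term $(k,p)$ with $p$ maximal. After the change of variables $x=f^{s+pL}z$, the integral has the form $\int He^{a_kg_k}d\mu$, where
$$\log H=-\int_0^{s+pL}\sigma\circ f^{t}dt+\sum a_{k'}\,g_{k'}\circ f^{nL}.$$
The last sum runs over the remaining terms, which have $n\ge0$ and $(k',n)\ne(k,0)$.

A stable move at $k$ changes the first part by $O(\gamma_k)$. It changes $g_{k'}\circ f^{nL}$ by $O(e^le^{-c(nL+|k-k'|)})$. Since $nL+|k-k'|\ge L$, the factor $e^l$ is absorbed by halving $c$. Now use $e^{a_kg_k}\le1+a_kg_k+O(a_k^2)$ and (3.1):
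$$\int He^{a_kg_k}d\mu\le\Big[1+O\Big(a_k^2+|a_k|\gamma_k+|a_k|\sum_{k'\in\cal K}e^{-c|k-k'|}|a_{k'}|\Big)\Big]\int H\,d\mu .$$
The product of these factors gives (4.1).

By the entropy inequality, $f^T_*\ell(\Psi_s)$ is at most the relative entropy plus $\log\mu(e^{\Psi_s})$. Integrate over $s\in[0,L)$, divide by $T$, and pass to the limit. This gives
$$\sum_{k\in\cal K}a_k\rho(g_k)\le L\rho(\sigma)+O\Big(\sum_{k\in\cal K}(a_k^2+\gamma_k^2)\Big).$$
Take $a_k$ to be a small constant times $\rho(g_k)$ and add the $L$ residue classes. We get
$$\sum_k\rho(g_k)^2\lesssim l^2\rho(\sigma)+\|\gamma\|^2 .$$

Let $\eta_k(l)$ be the supremum of $|\rho({\cal T}_\psi G-G)|$ over all moves at $k$ and all $G$ of class $(k,l)$. Then $\eta_k=\sup_ll^{-3}\eta_k(l)$ has the required properties. ∎

## 5. The distance to local equilibrium.

Let $w$ be a weight with $w_k=1$. Write $\|g\|_w$ for $\sup|g|$ plus the $2\theta$-Hölder constant of $g$ with respect to $d_w$. A function $\varphi$ *has scale $r$* if, for all nodes $m,m'$,
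$$|\varphi|\le r,\qquad|Y_m\varphi|\le w_m,\qquad|Y'_{m'}Y_m\varphi|\le w_mw_{m'}/r .$$
The main technical step is the following lemma, proved in Appendix B.

**Lemma 5.1.** *Let $\varphi$ have scale $r$, with $r$ below a threshold independent of $N$ and $\lambda$. Then $Y_k\varphi$ is the sum of a function $g'$ with $\|g'\|_w\lesssim1$ and of a superposition of coboundaries ${\cal T}_\psi G-G$ with total coefficient $O(r^{-C\varepsilon})$. The moves are at nodes within distance $2\varepsilon\log(1/r)$ of $k$. The functions $G$ satisfy $|G|\le1$ and $|G(x)-G(y)|\lesssim r^{-C}d_w(x,y)^{c_0}$.*

Scales $r\in[r_0,1]$, with $r_0$ fixed, can be treated by comparison with $\lambda=0$. Let $h>0$ be small and $\lambda\le h^2$. If $Y=U$ or $S$, let $\psi$ be the corresponding move at $k$ of duration $h$. If $Y=Z$, let $\psi$ be the commutator of the stable and unstable moves at $k$ of duration $(h/2)^{1/2}$. Then
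$$g'=Y_k\varphi-h^{-1}({\cal T}_\psi\varphi-\varphi)$$
is $O(h^{1/2}/r_0)$, and its $c_0$-Hölder constant is $O(1/(hr_0))$. By interpolation,
$$\|g'\|_w\lesssim h^{1/4}/r_0 . \tag{5.1}$$

**Proposition 5.2.** *For $\rho\in{\cal S}_0(\beta)$ we have ${\cal N}_j\lesssim\sum_ke^{-\theta|k-j|/2}\eta_k$. Consequently*
$$\|{\cal N}\|^2\lesssim\rho(\sigma)+\lambda^2\|\nabla\beta\|^2 . \tag{5.2}$$

*Proof.* Fix $j$ and put $\omega_m=e^{-|m-j|}$. Let ${\cal L}=Z^2+U^2+S^2$ be the Laplacian of $\Sigma$. We use the standard heat kernel bounds on a compact manifold. A derivative of order $p\ge1$ of $e^{s{\cal L}}g$ is $O(s^{-p/2})$ times $\sup|g|$. It is also $O(s^{(\theta-p)/2}e^{-c's})$ times the $\theta$-Hölder constant of $g$, where $c'>0$ depends on $M$.

Let $g$ be as in the definition of ${\cal N}_j$, and let $P_t=\prod_m\exp(t\omega_m^{-2}{\cal L}_m)$. Put
$$\varphi_{k,Y,r}=r^{2-\theta}\omega_k^{-\theta}\,Y_kP_tg\qquad\text{with }t=\omega_k^2r^2 .$$
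Since $P_tg$ tends to a constant as $t\to\infty$,
$$\nu(g)=-2\sum_{k,Y}\omega_k^\theta\int_0^\infty r^{\theta-1}\,\nu(Y_k\varphi_{k,Y,r})\,dr . \tag{5.3}$$
For $r\le1$, the function $\varphi_{k,Y,r}$ is a bounded multiple of a function of scale $r$ for the weight $w^k=\omega/\omega_k$. For $r>1$, it is $O(e^{-c'r^2/2})$ times a function of scale $1$.

Let ${\cal N}_{jk}=\sup\{|\nu(g')|:\|g'\|_{w^k}\le1\}$. We apply Lemma 5.1 for $r\le r_0$, and (5.1) for $r>r_0$. Up to the coefficients already counted, the functions $G$ that occur in a move at $m$ are of class $(m,l)$ with $l\lesssim1+|k-j|+|\log r|$. We may therefore use Lemma 4.1(b), recalling that coboundaries have zero $\mu$-integral. Since $C\varepsilon<\theta/2$, the integrals over $r$ converge, and (5.3) gives
$${\cal N}_j\le C_1(r_0,h)\sum_ke^{-\theta|k-j|/2}\eta_k+O\big(r_0^\theta+h^{1/4}/r_0\big)\sum_k\omega_k^\theta{\cal N}_{jk}.$$

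Suppose $\|g'_k\|_{w^k}\le1$ for all $k$. The increment of $\sum_k\omega_k^\theta g'_k$ between $x$ and $y$ is at most
$$\sum_k\omega_k^\theta\min\big\{2,(d_j(x,y)/\omega_k)^{2\theta}\big\}\lesssim d_j(x,y)^\theta .$$
Hence $\sum_k\omega_k^\theta{\cal N}_{jk}\lesssim{\cal N}_j$. Since ${\cal N}_j$ is finite, this term is absorbed by the left side if we take $r_0$ small, then $h$ small, then $\lambda_0\le h^2$. Finally, (5.2) follows from Lemma 4.1(b) and $\|\gamma\|\lesssim\lambda\|\nabla\beta\|$. ∎

## 6. The currents.

**Proposition 6.1.** *There is $\alpha>0$ such that every steady state satisfies*
$$\|{\cal N}\|\lesssim\lambda\|\nabla\beta\|,\qquad
\Big\|\big(J_i-\tfrac12\lambda^2\Phi(v_{i-1},v_i)\nabla\beta_i\big)_i\Big\|\lesssim\lambda^{2+\alpha}\|\nabla\beta\| .$$

*Proof.* Both inequalities are preserved by weak limits in $(\rho,\beta)$ and by convex combinations. We may thus take $\rho\in{\cal S}_0(\beta)$.

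Reversing the velocity of node $i$ preserves $\mu$ and changes the sign of $I_i$. So $\mu(I_i)=0$ and $|J_i|\lesssim\lambda{\cal N}_i$. By (1.1),
$$\rho(\sigma)=\sum_i\nabla\beta_i\,J_i\lesssim\lambda\|\nabla\beta\|\,\|{\cal N}\| .$$
With (5.2), this proves the first inequality.

For the second, let $T=\frac1{10}\log(1/\lambda)$ and $g=I_i\circ f^T$. By invariance, $J_i=\lambda\mu(g)+\lambda\nu(g)$. By (1.1),
$$\mu(g)=\lambda\sum_m\nabla\beta_m\int_0^T\mu(I_m\cdot I_i\circ f^t)\,dt .$$
Reversing the velocity of node $m$ shows that the integrand is $O(e^{2t-|m-i|})$.

We also have $I_i\circ f^t=I_i\circ f_\times^t+O(\lambda e^{2t})$, and the marginal of $\mu$ on any four nodes has density $1+O(\lambda)$. So the integrand differs by $O(\lambda e^{2t})$ from $\rho_\times(I_m\cdot I_i\circ f^t_\times)$. This correlation vanishes for $m\ne i$, as one sees by integrating over node $\max(m,i)$. Taking the geometric mean of the two bounds, and using exponential decay for $t>T$, we obtain for some $\alpha>0$
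$$\mu(g)=\tfrac12\lambda\Phi(v_{i-1},v_i)\nabla\beta_i+O\Big(\lambda^{1+\alpha}\sum_me^{-|m-i|/2}|\nabla\beta_m|\Big).$$

To estimate $\nu(g)$, put $\tau=e^{-T/4}$ and
$$\bar g=\tau^{-1}\int_0^\tau{\cal T}_{\psi^u_{i,t}}g\,dt .$$
By Lemma 4.1(a), $|\nu(g-\bar g)|\lesssim\tau\gamma_i$. Up to $O(\lambda e^{2T})$, the value of $\bar g$ is the average of $I_i$ over a horocycle arc in the $i$-th factor, of length at least $e^{T/2}$.

By Burger's theorem [7], there is $\alpha_0\in(0,1)$ such that the average of a smooth function over any horocycle arc of length $L\ge1$ differs from its mean by $O(L^{-\alpha_0})$ times its $C^3$ norm. The mean of $I_i$ over the $i$-th factor is zero, so $|\bar g|\lesssim e^{-\alpha_0T/2}$. The $c_0$-Hölder constant of $\bar g$ for $d_i$ is $O(e^{2T})$. For $\theta$ small, its $\theta$-Hölder constant is therefore $O(e^{-\alpha_0T/4})$.

Thus $|\nu(g)|\lesssim\lambda^\alpha(\gamma_i+{\cal N}_i)$ for a suitable $\alpha>0$, and the first inequality completes the proof. ∎

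## 7. Stable temperature profiles: proof of the theorem.

Write $b_j=\beta_j^{1/2}$ and $\nabla b=(\Delta/N){\bf 1}+z$, with $z$ orthogonal to the constant vector $\bf 1$. Then
$$\max_j|b_j-b_0-j\Delta/N|\le N^{1/2}\|z\| . \tag{7.1}$$
Consider the ball ${\cal B}=\{z:\|z\|\le\kappa|\Delta|N^{-1/2}\}$. The constant $\kappa\in(0,1)$ depends only on $K$. We choose it so that the profiles in $\cal B$ stay in a fixed compact subinterval of $(0,\infty)$ and, in case (i), within $2\varepsilon_0$ of $\beta_0$.

In case (i) with $\varepsilon_0$ small, such profiles are narrow and Proposition 6.1 applies. In case (ii) we may assume $|\beta_N-\beta_0|>\varepsilon_0$, and Appendix C shows that Proposition 6.1 holds on $\cal B$.

Since $\Phi$ is smooth and $\Phi(v,v)=v\Phi(1,1)$,
$$\tfrac12\Phi(v_{i-1},v_i)\nabla\beta_i=\Phi(1,1)\nabla b_i+O\big((\nabla b_i)^2\big).$$
The vector ${\cal J}=(J_i)_i/(\lambda^2\Phi(1,1))$ therefore satisfies
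$$\|{\cal J}-\nabla b\|\le\vartheta\|\nabla b\|,\qquad\vartheta=O\big(\lambda^\alpha+\max_i|\nabla b_i|\big). \tag{7.2}$$
In both cases $\vartheta\le\kappa/2$, provided $\varepsilon_0$ and $\lambda_0$ are small.

Let $\Pi$ be the orthogonal projection onto ${\bf 1}^\perp$. To $z\in\cal B$ we associate the set of vectors $\Pi(\nabla b-{\cal J})=z-\Pi{\cal J}$, where $\rho$ ranges over ${\cal S}(\beta)$. This set is nonempty, compact and convex. The correspondence has a closed graph, by the definition of $\cal S$. By (7.2) its values lie in $\cal B$. Kakutani's theorem gives a fixed point. There $\Pi{\cal J}=0$, so we have an STP.

For any STP satisfying (7.2), write ${\cal J}={\cal J}_*{\bf 1}$. Then
$$N({\cal J}_*-\Delta/N)^2+\|z\|^2\le\vartheta^2\big(\Delta^2/N+\|z\|^2\big).$$
Since $\vartheta\le1/2$, we get $\|\nabla b\|\lesssim|\Delta|N^{-1/2}$, and hence $\vartheta\lesssim\lambda^\alpha+|\Delta|N^{-1/2}$. The same inequality now bounds $|N{\cal J}_*-\Delta|$ and $N^{1/2}\|z\|$ by $O(\vartheta|\Delta|)$. This gives (2.1) and, with (7.1), also (2.2). The first inequality of Proposition 6.1 gives (2.3). ∎

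## Appendix A: proof of Lemma 3.1.

We identify tangent vectors with elements $\xi=(\xi_m)$ of ${\rm sl}_2^{N+1}$, and put $|\xi|=\sum_m|\xi_m|$. For nearby points, $y\ominus x$ is the small $\xi$ with $y=xe^\xi$. Differences of this kind add up to quadratic errors. If two curves have velocities $X$ and $X'$, their difference $\xi$ satisfies
$$\dot\xi=X'-X-[X,\xi]+O\big(|\xi||X'-X|+|\xi|^2\big). \tag{A.1}$$
We treat unstable objects. The stable ones follow by reversing time.

**Green's functions.** The derivative $Df^t$ solves $\dot\xi=(A+\lambda B(f^tx))\xi$. The constant matrix $A$ multiplies $U_m,Z_m,S_m$ by $v_m,0,-v_m$, and we call its three spectral projections $\pi_0^u,\pi_0^c,\pi_0^s$. The matrix $B$ is block tridiagonal. Its $m$-th row is a uniformly smooth function of $x_{m-1},x_m,x_{m+1}$. We use the algebra norm
$$\|Q\|_a=\sum_pe^{a|p|}\sup_m|Q_{m,m+p}| .$$

Let ${\cal G}_0(t,s)=e^{(t-s)A}(1-\pi_0^u)$ for $s<t$, and ${\cal G}_0(t,s)=-e^{(t-s)A}\pi_0^u$ for $s>t$. On any time interval, and for small $\lambda$, the Neumann series ${\cal G}=\sum_p(\lambda{\cal G}_0B)^p{\cal G}_0$ converges, with
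$$\|{\cal G}(t,s)\|_a\lesssim e^{\varepsilon(t-s)}\quad(s<t),\qquad\|{\cal G}(t,s)\|_a\lesssim e^{-(1-2\varepsilon)(s-t)}\quad(s>t).$$
This is the usual proof of roughness of dichotomies [10], and its constants do not involve $N$.

On the whole line, this construction and its time reverse give the invariant projections $\pi^u,\pi^c,\pi^s$ onto bundles $E^u,E^c,E^s$. They are within $O(\lambda)$ of the constant projections. With $\pi^{cu}=\pi^c+\pi^u$ and $t\ge0$, we have
$$\|Df^{\pm t}\|_a\lesssim e^{(1+2\varepsilon)t},\qquad\|Df^{-t}\pi^{cu}\|_a\lesssim e^{\varepsilon t},\qquad\|Df^t\pi^s\|_a\lesssim e^{-(1-2\varepsilon)t}.$$

On $[-n,0]$, with $n\le\infty$, put $u^n=u_0+\lambda{\cal G}Bu_0$, where $u_0(t)=e^{tA}U_j$. Then $u^n(x;t)=Df^tV_j^n(x)$, where $V_j^n(x)=u^n(x;0)$ and $\pi_0^uV_j^n=U_j$. The $m$-th component of $u^n(x;t)$ is $O(e^{-(1-2\varepsilon)|t|-a|m-j|})$.

The fields $V^n_j$ are smooth for finite $n$, and converge uniformly to $V_j^u:=V_j^\infty$. The fields $V_j^u$ form a frame of $E^u$. These bounds prove (a), once the flows are constructed. From now on $V=V_j^u$ and $u=u^\infty$.

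Comparing two orbits, we have
$$u(y;t)-u(x;t)=\lambda\int_{-\infty}^0{\cal G}_x(t,s)\,[B(f^sy)-B(f^sx)]\,u(y;s)\,ds . \tag{A.2}$$
The integrand is $O\big(e^{-(1-3\varepsilon)|s|}\min\{1,e^{(1+2\varepsilon)|s|}d_j(x,y)\}\big)$. Hence, for all $t\le0$,
$$|u(y;t)-u(x;t)|\lesssim d_j(x,y)^{1-5\varepsilon}. \tag{A.3}$$

**Regular matrices.** Call a matrix function $Q(x)$ *regular* if
$$|Q_{mm'}(x)|\lesssim e^{-ca|m-m'|},\qquad|Q_{mm'}(x)-Q_{mm'}(y)|\lesssim d_{m'}(x,y)^c .$$
By taking geometric means, the exponential factor may be included in the second bound. Regularity is thus preserved by products, by solving linear differential equations over a bounded time, and by inversion sufficiently near a fixed invertible block-diagonal matrix.

The analogue of (A.2) for $\cal G$, together with Gronwall's inequality, shows that the entries of ${\cal G}(t,s)$ and $Df^t$ in column $m$ vary by $O(e^{C(|t|+|s|)}d_m^c)$. In particular the invariant projections are regular. An integral over $s$ of products of these factors, whose integrand is $O(e^{-|s|/2})$, is again Hölder: split it at $|s|=c\log(1/d_m)$.

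**Divergence.** Differentiating $u^n$ gives
$$dV_j^n(\xi)=\lambda\int_{-n}^0{\cal G}(0,s)\,dB(f^sx)(Df^s\xi)\,u^n(s)\,ds .$$
The divergence with respect to $\rho_\times$ is the trace of this map. Since $Df^s{\cal G}(0,s)={\cal G}(s^+,s)$, cyclicity of the trace removes the growing factor:
$${\rm div}\,V_j^n=\lambda\int_{-n}^0{\rm tr}\big[\xi\mapsto{\cal G}(s^+,s)\,dB(f^sx)(\xi)\,u^n(s)\big]\,ds .$$
(Compare the divergence formulas of [14].) The integrand is $O(e^{-|s|/2})$, because the components of $u^n(s)$ are summable. Adding the derivative of the log-density of $\mu$, we find that ${\rm div}_\mu V_j^n$ converges uniformly to a function that is $O(\lambda)$ and $c$-Hölder for $d_j$.

**Linearization along $E^{cu}$.** Define the regular matrix
$$\Xi(x)\xi=\lambda\int_{-\infty}^0{\cal G}(0,s)\,dB(f^sx)(Df^s\pi^{cu}\xi)\,u(s)\,ds .$$
We claim that
$$V(xe^\xi)-V(x)=\Xi(x)\xi+O\big(|\xi|^{1+c}+|\pi^s\xi|^{1-5\varepsilon}\big). \tag{A.4}$$
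By (A.3) we may assume $\xi\in E^{cu}(x)$. Put $\zeta=|\xi|$. For $s\le0$ with $|s|\le\frac32\log(1/\zeta)$, Duhamel's formula and a continuity argument give
$$f^s(xe^\xi)\ominus f^sx=Df^s\xi+O\big(\zeta^2e^{(1+3\varepsilon)|s|}\big).$$

Now compare the integrand of (A.2), at $t=0$, with that of $\Xi\xi$. For $|s|\le c\log(1/\zeta)$, they differ by $O(\zeta^{3/2}e^{C|s|})$. From there up to $\frac32\log(1/\zeta)$, both are $O(\zeta e^{-|s|/2}+\zeta^2e^{6\varepsilon|s|})$. Beyond that, both are $O(\zeta e^{-|s|/2}+e^{-(1-3\varepsilon)|s|})$. Integration proves (A.4).

**Lemma A.1.** *Let $x_t$, $|t|\le1$, be an integral curve of $V$, and let $y_t$ be a curve with $|\dot y-V(y)|\le\zeta'$. Put $\xi_t=y_t\ominus x_t$, and assume $|\xi_0|\le\zeta$ and $\zeta'\le\zeta$, with $\zeta$ small.*

*(i) We have $|\xi_t|\lesssim\zeta^{1-C\varepsilon}$.*

*(ii) If $\zeta'=0$ and $\xi_0\in E^{cu}$, then $\xi_t=L(x_0)\xi_0+O(\zeta^{1+c})$. The matrix $L$ depends on $t$, is regular, and maps $E^{cu}(x_0)$ to $E^{cu}(x_t)$.*

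*(iii) If $\zeta'=0$, then $\pi^s\xi_t=H(x_0)\xi_0+O(\zeta^{1+c})$. The matrix $H$ depends on $t$ and $\zeta$, has operator norm $O(\zeta^{-\varepsilon})$, and varies by $O(\zeta^c)$ when $x_0$ is displaced by at most $\zeta^{1/2}$.*

*Proof.* Let $\bar\zeta=\max(\zeta,\max_t|\xi_t|)$, and suppose for now that it is small. Put $n=c_1\log(1/\bar\zeta)$, with $c_1$ a small absolute constant. The curves $f^{-n}x_t$ and $f^{-n}y_t$ differ by $Df^{-n}\xi_t+O(\bar\zeta^2e^{Cn})$. Their velocities are $u(x_t;-n)$ and $u(y_t;-n)+O(\zeta'e^{(1+2\varepsilon)n})$. By (A.1) and (A.3),
$$Df^{-n}(x_t)\xi_t=Df^{-n}(x_0)\xi_0+O\big(\bar\zeta^{1-5\varepsilon}+\zeta'e^{(1+2\varepsilon)n}+\bar\zeta^2e^{Cn}\big).$$
Apply $Df^n\pi^s$ at the point $f^{-n}x_t$. This gives
$$\pi^s\xi_t=H\xi_0+O\big(\bar\zeta^{1+c}+\zeta'\bar\zeta^{-\varepsilon}\big),\qquad H=(Df^n\pi^s)(f^{-n}x_t)\,Df^{-n}(x_0). \tag{A.5}$$
The operator norm of $H$ is $O(e^{4\varepsilon n})$, and on $E^{cu}$ it is $O(e^{-n/2})$.

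By (A.1) and (A.4),
$$\dot\xi=(\Xi-{\rm ad}\,V)\xi+O\big(\bar\zeta^{1+c}+|\pi^s\xi|^{1-5\varepsilon}+\zeta'\big). \tag{A.6}$$
Inserting (A.5) and using Gronwall's inequality gives $\bar\zeta\lesssim\zeta^{1-C\varepsilon}+\bar\zeta^{1+c}$. Enlarging the time interval continuously from $\{0\}$ proves (i).

We can now repeat the argument with $n=c_1\log(1/\zeta)$. Then (A.5) gives (iii), since a displacement of $x_0$ of size $\zeta^{1/2}$ changes $H$ by $O(e^{Cn}\zeta^c)$ and $c_1$ is small.

If $\xi_0\in E^{cu}$, (A.5) gives $\pi^s\xi_t=O(\zeta^{1+c})$. So (A.6) proves (ii), with $L$ the fundamental solution of $\dot L=(\Xi-{\rm ad}\,V)(x_t)L$. Letting $\zeta\to0$ shows that $L$ preserves $E^{cu}$. Its regularity follows from Lemma 3.1(b), which is proved next using only (i). ∎

Integral curves of $V$ exist by Peano's theorem and are unique by (i). They define $\psi_t=\psi^u_{j,t}$. Again by (i), the flows of $V_j^n$ converge uniformly to $\psi_t$.

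To prove (b), normalize $w_j=1$ and let $\zeta=d_w(x,y)$. If $\zeta$ is not small, (b) follows from (a). Otherwise put $D=\varepsilon\log(1/\zeta)$. Let $z_t$ agree with $\psi_tx$ at the nodes within distance $D$ of $j$, and with $y$ elsewhere. Then $|z_0\ominus y|\lesssim\zeta^{1-\varepsilon}$. By (A.3), and since $e^{-aD}=\zeta^{1/\varepsilon}$, we have $|\dot z-V(z)|\lesssim\zeta^{1-5\varepsilon}$. So (i) gives $|z_t\ominus\psi_ty|\lesssim\zeta^{1-C\varepsilon}$. The inner nodes have weight at most $\zeta^{-\varepsilon}$, and the outer ones contribute $O(\zeta)$ by (a). This proves (b).

For (c), pass to the limit in the change of variables formula for the flows of $V_j^n$. The function $R_\psi$ is the exponential of the integral of $\lim_n{\rm div}_\mu V_j^n$ along the trajectory. ∎

We write $L_\psi$ for the matrix in (ii). For stable moves it acts on $E^{cs}=E^c\oplus E^s$.

## Appendix B: proof of Lemma 5.1.

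**Notation.** Put $D=\varepsilon\log(1/r)$ and $r_i=r^{1+i\delta}$ for $i=-1,\dots,3$. Write $h=r_3$. After changing these numbers by bounded factors, we may assume that $1/h$ and $r_{-1}/h$ are powers of $2$. The symbol $O^*(X)$ means $O(r^{-C\varepsilon}X)$. Weights of nodes within distance $3D$ of $k$ are $O^*(1)$, and so are their inverses.

A function is *tame* if it is $O(r^{-C})$ and has $c$-Hölder constant $O(r^{-C})$ for $d_w$. A tame function of size $O^*(r^\delta)$ satisfies $\|g'\|_w\lesssim1$, by interpolation, because $\theta\ll\delta$.

We write $g\sim0$ if $g$ is the sum of such a function and of a superposition of coboundaries with total coefficient $O^*(1)$. The coboundaries must come from tame functions bounded by $1$, and from moves within distance $2D$ of $k$. We have to prove that $Y_k\varphi\sim0$. The basic relation is
$$g\sim{\cal T}_\psi g\qquad\text{if }g\text{ is tame and }O^*(1), \tag{B.1}$$
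valid for any product $\psi$ of boundedly many such moves.

Every function below is obtained by boundedly many operations of the following kinds: products, averages, division by powers of $r$, composition with moves, mollification, and use of entries of regular matrices. All these functions are therefore tame, by Lemma 3.1.

The vector fields treated below come from nodes $j$ with $|j-k|\le D$, and their $m$-th components are $O(r^{-C}e^{-ca|m-j|})$. Since $e^{-caD}=r^{c/\varepsilon}$, their components beyond distance $2D$ from $k$ are negligible. So is the effect of our moves on nodes beyond distance $3D$. We omit these errors. Derivatives of functions are taken only in the variables $x_m$ with $|m-k|\le3D$.

A *test function of level $i\in\{0,1,2\}$* is a tame function of size $O^*(r)$ whose first derivatives are tame and $O^*(1)$, and whose second derivatives are $O^*(1/r_i)$. The function $\varphi$ of Lemma 5.1 has level $0$.

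A tame function or vector field of size $O^*(1)$ is *slow* if it varies by $O^*(r^\delta)$ under displacements of size $O^*(r_{-1})$. The Jacobians $R_\psi$ and the entries of regular matrices are slow. Slowness is preserved by products and by composition with moves.

A vector field $X$ of size $O^*(1)$ is *good at level $i$* if $\chi\cdot X\varphi\sim0$ for all slow $\chi$ and all test functions $\varphi$ of level $i$. Good fields can be averaged, multiplied by slow functions, and changed by $O^*(r^\delta)$.

**Step 1: stable and unstable fields.** *Let $X$ be a tame section of $E^u$ of size $O^*(1)$, which varies by $O^*(r^\delta)$ under unstable moves of duration at most $r_{-1}$. Then $X$ is good at every level. The same holds for $E^s$ and stable moves.*

Write $X=\sum_mX^mV_m^u$; only $O(D)$ terms matter. By (B.1), the function $\chi X^m\cdot V_m^u\varphi$ is equivalent to the average of its images under ${\cal T}_{\psi^u_{m,t}}$ for $0\le t\le r_{-1}$. This average equals
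$$\chi X^m\,\frac{\varphi\circ\psi^u_{m,r_{-1}}-\varphi}{r_{-1}}+O^*(r^\delta)=O^*(r^\delta).$$

**Step 2: transport.** *Let $\psi$ be an unstable move within distance $D$ of $k$, and let $X$ be a section of $E^{cu}$ that is good at level $i+1$. Then*
$$\psi^*X=(L_{\psi^{-1}}X)\circ\psi$$
*is good at level $i$. The same holds for stable moves and $E^{cs}$.*

Let $\varphi$ have level $i$. Let $\tilde\varphi(y)$ be the average of $\varphi(\psi^{-1}(ye^z))$ against a smooth product kernel of width $r_{i+1}$ in the variables $z_m$, $|m-k|\le3D$. By Lemma A.1(i), the function being averaged oscillates by $O^*(r_{i+1})$ over the support of the kernel. Hence $\tilde\varphi$ has level $i+1$.

We compute $X\tilde\varphi(y)$ by a difference quotient of step $t=r_{i+2}$, with error $O^*(r^\delta)$. With $X=X(y)$, we have $ye^{tX}e^z=ye^ze^{tX'}$, where $X'$ is within $O^*(r^c)$ of both $X$ and $E^{cu}(ye^z)$. By Lemma A.1(i) and (ii),
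$$\psi^{-1}(ye^{tX}e^z)\ominus\psi^{-1}(ye^z)=tL_{\psi^{-1}}(y)X+O^*(tr^c).$$
The first derivatives of $\varphi$ at $\psi^{-1}(ye^z)$ and at $\psi^{-1}y$ differ by $O^*(r_{i+1}/r_i)$. Therefore
$$(X\tilde\varphi)\circ\psi=(\psi^*X)\varphi+O^*(r^\delta).$$

For slow $\chi$, the function $\tilde\chi=(\chi/R_\psi)\circ\psi^{-1}$ is slow, so that $\tilde\chi\,X\tilde\varphi\sim0$. Applying (B.1) gives $\chi\cdot(\psi^*X)\varphi\sim0$.

**Step 3: a conjugated stable flow.** Fix $j$ with $|j-k|\le D$. Put
$$\psi=\psi^u_{j,1},\qquad\Psi_t=\psi\circ\psi^s_{j,t}\circ\psi^{-1},\qquad X(y)=h^{-1}(\Psi_hy\ominus y).$$
By Lemma A.1(i), $X=O^*(1)$. *We claim that $X$ is good at level 2.*

For $\varphi$ of level $2$, Taylor's formula gives
$$X\varphi=h^{-1}(\varphi\circ\Psi_h-\varphi)+O^*(r^\delta).$$
For $0\le t\le r_{-1}$, the map $\Psi_t$ displaces points by $O^*(r_{-1})$ and has Jacobian $1+O^*(r^c)$. Multiply the difference quotient by $\chi$, apply ${\cal T}_{\Psi_t}$, and average over $t=0,h,\dots,r_{-1}-h$. The sum telescopes to
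$$\chi\,\frac{\varphi\circ\Psi_{r_{-1}}-\varphi}{r_{-1}}+O^*(r^\delta)=O^*(r^\delta),$$
which proves the claim.

**Step 4: the central part.** By Lemma A.1(iii),
$$\pi^sX=(HV_j^s)\circ\psi^{-1}+O(h^c).$$
This field is slow, so it is good by Step 1. Hence $\pi^{cu}X$ is good at level $2$. By Step 2, the field $X_1=\psi^*\pi^{cu}X$ is good at level $1$.

To remove the unstable part of $X_1$, we check the hypothesis of Step 1. Let $\tilde x=\psi^u_{m,t}x$ with $|t|\le r_{-1}$. Let $x'$ and $\tilde x'$ be the images of $x$ and $\tilde x$ under $\psi^s_{j,h}$. By (A.3) and its stable analogue, up to errors $O(r_{-1}^{1+c})$,
$$\tilde x\ominus x=tV_m^u(x),\qquad\tilde x'\ominus x'=tV_m^u(x').$$
By Lemma A.1(i), (ii) and the regularity of $L_\psi$, both $\psi\tilde x\ominus\psi x$ and $\psi\tilde x'\ominus\psi x'$ equal $tL_\psi(x)V^u_m(x)+O^*(r_{-1}^{1+c})$. Subtracting, we find
$$X(\psi\tilde x)-X(\psi x)=h^{-1}\big[(\psi\tilde x'\ominus\psi\tilde x)-(\psi x'\ominus\psi x)\big]=O^*\big(r_{-1}^{1+c}/h\big).$$
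This is $O^*(r^\delta)$, because $\delta\ll c$. So Step 1 applies to $\pi^uX_1$, and *$\pi^cX_1$ is good at level 1.*

**Step 5: averaging along a stable leaf.** The field $\pi^cX_1$ is rough, and we have no lower bound on its size. Averaging cures both defects. By Step 2, the fields $(\psi^s_{j,\tau})^*\pi^cX_1$ are good at level $0$. So is their average over $\tau=0,h,\dots,1-h$, which we call $P_j^h$.

With $x_\tau=\psi^s_{j,\tau}x$ and $y_\tau=\psi x_\tau$, this average is
$$P_j^h(x)=\sum_\tau Q_\tau\,(y_{\tau+h}\ominus y_\tau),\qquad
Q_\tau=L_{\psi^s_{j,-\tau}}(x_\tau)\,\pi^c(x_\tau)\,L_{\psi^{-1}}(y_\tau)\,\pi^{cu}(y_\tau).$$
The same formula defines $P_j^{h'}$ for every small dyadic $h'$.

As functions of $\tau$, the matrix $Q_\tau$ is $c$-Hölder in operator norm and the curve $y_\tau$ is $(1-C\varepsilon)$-Hölder, both with bounded constants. The exponents add up to more than $1$, so we can argue as for Young's integral [19]. Halving the step changes each of the $1/h'$ terms by $O(h'^{\,1+c-C\varepsilon})$. Hence $P_j^{h'}$ converges to a field $P_j$, with
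$$|P_j-P_j^{h'}|\lesssim h'^{\,c}. \tag{B.2}$$
In particular $P_j$ is good at level $0$.

The fields $P_j$ are defined for all nodes $j$ and do not depend on $r$. The $m$-th component of $P_j^{h'}$ is $O(h'^{-1}e^{-ca|m-j|})$, and its $c$-Hölder constant for $d_j$ is $O(h'^{-C})$. Optimizing $h'$ against (B.2) shows that the $P_j$ are the columns of a regular matrix.

For $\lambda=0$, the increment $y_{\tau+h'}\ominus y_\tau$ is $h'\,{\rm Ad}(e^{-U_j})S_j=h'(S_j+2Z_j-U_j)$. The four factors of $Q_\tau$ send $S+2Z-U$ successively to
$$2Z-U,\qquad2Z+U,\qquad2Z,\qquad2Z-2\tau S .$$
So $P_j=2Z_j-S_j$ when $\lambda=0$. For fixed $h'$, the sum $P_j^{h'}$ converges to its unperturbed value as $\lambda\to0$, uniformly in $N$, $j$ and $x$. By (B.2), the same is true of $P_j$.

**Conclusion.** For small $\lambda$, the matrix with columns $V_j^u,V_j^s,P_j$ is regular and close to the constant invertible matrix with columns $U_j,S_j,2Z_j-S_j$. Its inverse is therefore regular. Thus $Y_k$ is a combination of the fields $V_j^u,V_j^s,P_j$ with slow coefficients of size $O(e^{-ca|j-k|})$. The terms with $|j-k|>D$ are negligible, and the others are good at level $0$. Hence $Y_k\varphi\sim0$. ∎

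## Appendix C: arbitrary end temperatures.

Let the $\beta_j$ lie in a fixed compact subinterval of $(0,\infty)$. Assume that $N\ge\lambda^{-2}$ and that $\|\nabla\beta\|$ lies between two constant multiples of $N^{-1/2}$. This covers a neighborhood of the ball $\cal B$ in case (ii) of Section 7. We show that Proposition 6.1 still holds. Below, $c'$ and $C'$ denote constants that may depend on the interval.

For each $j$, let $F^j$ be the chain obtained by clipping all speeds to the interval $[(1-\varepsilon)v_j,(1+\varepsilon)v_j]$. By the Cauchy–Schwarz inequality, $F^j$ and $F$ have the same speeds within distance $N_1$ of $j$, where $N_1\gtrsim N$.

After a change of time unit, Lemmas 3.1 and 5.1 apply to $F^j$. We take Jacobians with respect to the original $\mu$; the proofs use only that its log-density is $\lambda$ times a sum of uniformly smooth nearest-neighbor terms. The proof of Proposition 5.2 uses $\rho$ only through its values on coboundaries. It gives
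$${\cal N}_j\lesssim\sum_ke^{-\theta|k-j|/2}\eta_{k,j}, \tag{C.1}$$
where $\eta_{k,j}=\sup_ll^{-3}\eta_{k,j}(l)$ is defined as in Section 4, using the moves of $F^j$ at $k$.

For the true chain $F$, the Neumann series of Appendix A still converge, with other rates. They give smooth fields $V_k^n$ and their stable analogues. The flows of these fields satisfy (3.1), and satisfy Lemma 3.1(a) for $0\le s\le n$ with $e^{-c's}$ in place of $e^{-s/2}$.

We compare these fields, and their divergences, with those of $F^j$. Put $p=(N_1-|k-j|)/4$, and suppose $p>0$.

- Terms of order greater than $p$ in the two series are $O(e^{-p})$.
- The other terms involve only nodes within distance $p+2$ of $k$, where the speeds agree. At these nodes, orbits of the two chains from the same point differ by $O(e^{C'|s|-p})$ at time $s$.
- Times $|s|>c'p$ contribute an amount exponentially small in $p$.

So for large $n$, the fields and their divergences differ by $O(e^{-c'p})$. By Lemma A.1(i) applied to $F^j$, a bound of the same form holds for the moves and their Jacobians.

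Consequently, a coboundary of $F^j$ built from a function of class $(k,l)$ differs from a coboundary of the true smooth flow by at most
$$O\big(\min\{1,e^{l-c'p}\}\big)=O\big((l+|k-j|)^2/N^2\big).$$

The proof of Lemma 4.1 uses two properties of a coboundary $g_k$: its Hölder bound, and the estimate of $\int Hg_k\,d\mu$ through (3.1). For the second we now use the true smooth flow with $n\ge T$. The proof goes through with the last error added to $\gamma_k$. For each integer $m$ we obtain
$$\sum_k\eta_{k,k+m}(l)^2\lesssim l^2\rho(\sigma)+\|\gamma\|^2+(l+|m|)^4N^{-3}.$$
Multiply by $l^{-6}$, sum over $l$, and use (C.1). This gives (5.2) with an additional term $N^{-3}$. Since $N^{-3}\lesssim\lambda^4\|\nabla\beta\|^2$, that term is harmless.

In the rest of Section 6 we take $T=c'\log(1/\lambda)$ and $\tau=e^{-v_iT/2}$, and use the unstable moves of $F^i$. There $l\lesssim\log(1/\lambda)$. So the additional errors in $\nu(g-\bar g)$ have $\ell^2$ norm
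$$O\big(N^{-3/2}\log^2(1/\lambda)\big)=O\big(\lambda^{3/2}\|\nabla\beta\|\big).$$
Proposition 6.1 follows, with $\alpha$ and $\theta$ depending on the interval. ∎
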